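# Forbidden Cycles and the Complexity of Counting Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The exact enumeration of quadrilateral-free graphs is an old problem of Harary and Palmer. We prove that the number of labelled quadrilateral-free graphs on $n$ vertices, as a function of $n$ alone, is complete for Valiant's class $\#\mathrm P_1$. The same holds for graphs of girth at least $g$, for each $g\ge5$, and for $C_{4i+2}$-free graphs, for each $i\ge 1$. None of these sequences can be computed in time polynomial in $n$ unless $\mathrm E=\mathrm{NE}$. We also prove that counting connected graphs with $n$ vertices and $n+k$ edges becomes $\#\mathrm P_1$-complete as soon as any nonempty finite set of cycles is forbidden, even for $k\le n^{\varepsilon}$. The proofs recover finer and finer statistics of the graphs from the leading $p$-adic digits of the counts.

## 1 Introduction

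All graphs here are labelled and simple. Given a set $\xi$ of graphs, a graph is *$\xi$-free* if none of its subgraphs, induced or not, is isomorphic to a member of $\xi$.

With nothing forbidden, connected graphs are easy to count, and Wright [15] found a recurrence for the exponential generating function (EGF) of those with $k$ more edges than vertices. Harary and Palmer [8] asked for the enumeration of graphs without triangles or quadrilaterals. Ravelomanana and Thimonier [11] extended Wright's recurrence to $\xi$-free graphs. Their equation has additional unknown terms, and they solved it for triangles with $k=1,2$. Asymptotic enumeration has advanced greatly since then. For instance, Yang [16] has shown that there are $2^{(1/2+o(1))n^{3/2}}$ quadrilateral-free graphs. No efficient exact formula has been found.

Wilf [14] proposed to judge an enumeration formula by the time needed to evaluate it, the standard benchmark being time polynomial in $n$ (see Pak [10]). The matching complexity class is Valiant's $\#\mathrm P_1$ [13]. It consists of the functions $f(n)$ that count the accepting runs of a nondeterministic polynomial-time machine on the input $1^n$. It contains the counting sequence of every class of labelled graphs recognizable in polynomial time. A member is *complete* if every other member can be computed in polynomial time from an oracle for it, with queries written in unary.

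The complete problems that we know of in the literature have a machine built into their definition. This is so for Valiant's original example, the first-order sentence of Beame, Van den Broeck, Gribkoff and Suciu [1], and the tiling problems of Kuang et al. [9]. A classical sequence leaves no room for such a construction, since its definition is fixed and its only input is $n$.

We determine the complexity of two classical problems:

1. counting graphs without prescribed even cycles by their number of vertices;
2. counting connected graphs without prescribed cycles by their numbers of vertices and edges.

Throughout, $\Theta$ is a nonempty finite set of integers at least $3$, and $\xi=\{C_\ell:\ell\in\Theta\}$. Write $a(n)$ and $c(n)$ for the numbers of $\xi$-free graphs and connected $\xi$-free graphs on $[n]$. Write $a(n,m)$ and $c(n,m)$ for the numbers of those with $m$ edges.

### 1.1 The number of $\xi$-free graphs on $n$ vertices

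**Theorem 1.** *Suppose that $\Theta$ has even members and that either*

*(i) they are exactly $4,6,\dots,2h$ for some $h\ge2$, or*

*(ii) none of them is divisible by $4$.*

*Then $a(n)$ and $c(n)$ are $\#\mathrm P_1$-complete.*

Case (i) includes quadrilateral-free graphs and graphs of girth at least $g\ge5$. Case (ii) includes $C_6$-free and $C_{10}$-free graphs.

A polynomial-time formula for quadrilateral-free graphs would therefore give one for every efficiently recognizable class of labelled graphs. It would imply $\mathrm E=\mathrm{NE}$ by Book [3]. It would also imply $\mathrm P=\mathrm{BPP}$ and $\mathrm{PH}\subseteq\oplus\mathrm P$ by Goldsmith, Ogihara and Rothe [6].

### 1.2 The number of $\xi$-free $(n,n+k)$ components

**Theorem 2.** *For every nonempty finite $\Theta$, computing $c(n,n+k)$ from $n$ and $k$ in unary is $\#\mathrm P_1$-complete. For each fixed $\varepsilon>0$, it remains so under the restriction $k\le n^\varepsilon$.*

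Thus, unless all of $\#\mathrm P_1$ is easy, the recurrence of [11] cannot be solved in time polynomial in $k$ for any nonempty finite set of forbidden cycles. Exact counting is hard even inside the range $k=o(n^{1/3})$ where [11] obtains asymptotics.

We do not settle the one-parameter problem for every $\Theta$. In particular, Theorem 1 does not cover $\{3\}$ or $\{8\}$.

### 1.3 An outline of the paper

Section 2 collects notation and elementary tools. Section 3 shows how a count modulo a power of a large prime isolates highly symmetric graphs. Section 4 uses this to pass from one parameter to two. Section 5 passes from two parameters to vertex-coloured graphs with local constraints. Section 6 finds the runs of a Turing machine among these coloured graphs and concludes.

Deriving congruences from actions of $p$-groups is classical; see Blatter and Specker [2], Gessel [5] and Sagan [12]. Such actions have also been used in hardness proofs for counting subgraphs of an input graph [4]. Interpolation and Chinese remaindering have been standard in counting reductions since Valiant's work, and the covers in Section 6 are the voltage graphs of [7]. What is new here is the repeated use of such congruences to recover statistics that the original sequence does not record.

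## 2 Notations

Put $M=\max\Theta$ and abbreviate "$\xi$-free" to *free*. We write $e(G)$ for the number of edges of $G$ and $d(v)$ for the degree of $v$. The graph $K_2$ counts as 2-connected.

Numerical inputs are in unary. *Computable* means computable in polynomial time with the oracle under discussion. Constants and polynomials may depend on $\Theta$ and on the function of $\#\mathrm P_1$ being reduced. Only a bounded number of reductions will be composed.

**Remark 3 (components and blocks).** If graphs carry a weight that is multiplicative over components, the EGFs of all graphs and of connected graphs satisfy $A=\exp C$. If the weight is multiplicative over blocks, the EGF $B$ of 2-connected graphs satisfies $C'(z)=\exp B'(zC'(z))$; see [8]. With boundedly many variables, these identities convert any one table of counts into the others in polynomial time. In particular, oracles for $a$ and for $c$ are interchangeable.

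**Remark 4 (large primes).** All our counts have polynomially many bits. By the Chinese remainder theorem, it suffices to compute them modulo each prime $p\in[N,2N]$, where $N$ is a sufficiently large polynomial in the input. We call such a prime *large*. A polynomial whose integer coefficients are smaller than $p/2$ in absolute value is determined by its value at $p$.

The next lemma recovers a distribution from its moments. We also use it for constant polynomials.

**Lemma 5.** *Fix $K$ and $y_0\in\{0,1\}$. Let $\mathcal P$ be a multiset of at most $2^N$ polynomials, each of degree at most $N$ with integer coefficients in $[0,N]$. Suppose that the polynomials $\sum_{P\in\mathcal P}P(y)^b$ are computable from $N$ and $b$. Then one can count the members of $\mathcal P$ by their Taylor coefficients of orders $0,\dots,K$ at $y_0$.*

**Proof.** The Taylor coefficients $\alpha_i$ of $P$ are integers in $[0,(2N)^{i+2}]$. Put $Z=8(2N)^{K+3}$ and $H=Z^{K+1}$. The number $x_P=Z^KP(y_0+1/Z)$ lies in $[0,H]$. It is within $1/4$ of the integer $\sum_{i\le K}\alpha_iZ^{K-i}$, whose digits in base $Z$ are the required coefficients. The power sums of the $x_P$ are computable.

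For an integer $t$, consider the polynomial
$$\phi(x)=\Pr\big(\mathrm{Bin}(b,x/H)>b(t+\tfrac12)/H\big).$$
By Hoeffding's inequality, $\phi(x_P)$ differs from the indicator of $x_P>t+\frac12$ by at most $\exp(-b/(8H^2))$. With $b=8H^2(N+2)$, rounding $\sum_P\phi(x_P)$ gives the number of $P$ with $x_P>t+\frac12$. Take differences in $t$. ∎

## 3 The link between symmetry and divisibility

Let $p>M$ be prime. The set $V(r,B)$ consists of $[r]$ and of $B$ disjoint copies of $\mathbb Z_p$, called *cells*. The group $\mathbb Z_p^B$ acts by translating each cell independently and fixing $[r]$. Any invariant family of structures on $V(r,B)$ has cardinality congruent modulo $p$ to its number of fixed points. We need a refinement of this fact.

**Lemma 6.** *The stabilizer of a graph on $V(r,B)$, possibly vertex-coloured, has a basis of vectors with pairwise disjoint supports.*

**Proof.** The stabilizer is an intersection of subspaces, each constraining at most two coordinates. It is therefore defined by equations $x_i=0$ and $x_i=\lambda x_j$ with $\lambda\ne0$. Each class of coordinates linked by these equations either vanishes or contributes one basis vector. ∎

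The union of the cells in one of these supports is called a *rotor* of the graph. A graph with $\rho$ rotors has an orbit of size $p^{B-\rho}$. So if every member of an invariant family $\mathcal F$ has at most $b$ rotors, then
$$|\mathcal F|\equiv\#\{\Gamma\in\mathcal F:\Gamma\text{ has exactly }b\text{ rotors}\}\pmod{p^{B-b+1}}.\tag{1}$$

A union $I$ of cells is a rotor of $\Gamma$ exactly when two conditions hold:

- each vertex outside $I$ is adjacent to all or none of each cell of $I$;
- the translations of the cells of $I$ that preserve $\Gamma[I]$ form a line with full support.

The vertices outside $I$ with a neighbour in $I$ are its *hubs*. Under the line, the edges meeting $I$ fall into orbits of size $p$. A rotor with $j$ cells and $l$ such orbits has *type* $(j,l)$. An orbit joining a hub to a cell is a *hub orbit*. The remaining orbits are the edges of a *quotient* multigraph on the cells. The quotient is connected, since otherwise a part of $I$ could be translated alone.

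An edge between two distinct rotors forces a $K_{p,p}$. Distinct rotors are therefore non-adjacent if $\Gamma$ has fewer than $p^2$ edges, or if $\Gamma$ is free and $\Theta$ has an even member.

**Definition 7.** A *bundle of length* $\ell\ge2$ on $(u,v)$ consists of $p$ new internally disjoint paths of length $\ell$ from $u$ to $v$. For $\ell\ge3$ we allow $u=v$, and then call the bundle *closed*. A *diagram* $X$ on $[r]$ is a graph $G$ on $[r]$ together with, for each $2\le\ell\le M$, a list of $b_\ell$ ordered pairs that are to carry bundles of length $\ell$. Adding these bundles to $G$ gives the graph $X^p$.

We call $X$ free or 2-connected when $X^p$ is. Neither property depends on $p>M$ or on repetitions in the lists. Join two vertices of $[r]$ when they carry an edge or a bundle. A diagram without closed bundles is free exactly when its restrictions to the blocks of this underlying graph are free. So Remark 3 applies to such diagrams, with exponential variables marking the bundles.

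A *bundle rotor* of length $\ell$ is a rotor whose quotient is a path on $\ell-1$ cells and which has exactly two hub orbits, one at each end. Put
$$|\mathbf b|=\sum_\ell b_\ell,\qquad J=\sum_\ell(\ell-1)b_\ell .$$

**Lemma 8.** *Let $\mathcal K$ be a class of graphs closed under isomorphism, and let $J\le B$. The number of graphs of $\mathcal K$ on $V(r,B)$ with a marked set of $b_\ell$ bundle rotors of length $\ell$ for each $\ell$ is*
$$\frac{B!\,\big(p(p-1)\big)^{J-|\mathbf b|}}{(B-J)!\;2^{|\mathbf b|}\prod_\ell b_\ell!}\;\#\{X\text{ on }[r+p(B-J)]\text{ with list lengths }\mathbf b:\ X^p\in\mathcal K\}.\tag{2}$$

**Proof.** Order the marked rotors of each length and orient each one. Choose their cells in order, in $B!/(B-J)!$ ways. Consecutive cells are matched by an arbitrary affine bijection of $\mathbb Z_p$, and there are $p(p-1)$ of these. The hubs have degree at least $p$, so they lie among the remaining vertices, where they define the diagram. ∎

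When $J=B<p$, the factor in front in (2) is $p^{B-|\mathbf b|}$ times a known unit modulo $p$. This is exactly the digit that (1) retains.

For example, take $\xi=\{C_4\}$. A cell of a rotor has at most one hub. In a 2-connected graph a rotor thus needs at least two cells, and with two cells it is a bundle of length $3$. Such a bundle fits precisely on the non-adjacent pairs of vertices. This is how the number of edges becomes visible in a count by vertices alone.

## 4 From the number of vertices to the number of edges

In this section the oracle gives only $a(n)$.

### 4.1 Quadrilateral-free graphs and graphs of large girth

**Proposition 9.** *If the even members of $\Theta$ are $4,6,\dots,2h$, then $a(n,m)$ is computable.*

**Proof.** For $r\ge2$, let $\beta_\ell(r,b)$ count the 2-connected free diagrams on $[r]$ with $b$ bundles, all of length $\ell$.

*The first length.* Consider the 2-connected free graphs on $V(r,hb)$, whose number is computable. Every rotor has at least two distinct hubs. A shortest path between two hubs through the quotient lifts to a bundle of some length $\ell\ge2$, which contains $C_{2\ell}$. Hence $\ell\ge h+1$, and the rotor has at least $h$ cells.

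Suppose it has exactly $h$ cells, numbered $1,\dots,h$ along this path from a hub $u$ to a hub $v$. We check that it has no further edges.

- Another hub orbit, or an orbit between non-consecutive cells, would give a shorter path between distinct hubs.
- For $i<h$, an orbit inside cell $i$, or a second orbit between cells $i$ and $i+1$, would give two vertices of cell $i$ a common neighbour in cell $i$ or $i+1$. Their paths back to $u$ would close a forbidden $C_{2i+2}$.
- An orbit inside cell $h$ would form a $C_4$ with $v$.

So there are at most $b$ rotors, and if there are $b$, all are bundles of length $h+1$. Now (1) and (2) give $\beta_{h+1}(r,b)$ modulo every large $p$, and hence exactly.

*Increasing the length.* Let $\ell\ge h+1$. Let $\beta^*_\ell(r,i)$ count the pairs $(G,\mathcal E)$ in which $\mathcal E$ is a set of $i$ unordered pairs of distinct vertices, and bundles of length $\ell$ on $\mathcal E$ make $G$ into a 2-connected free graph. Then
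$$\beta_\ell(r,b)=2^b\sum_{i\le b}\mathrm{surj}(b,i)\,\beta^*_\ell(r,i),$$
where $\mathrm{surj}(b,i)$ counts surjections $[b]\to[i]$. This triangular system determines $\beta_\ell^*$ from $\beta_\ell$. We claim that, for large $p$,
$$\beta^*_\ell(r+pb,\,pb)\equiv\beta_{\ell+1}(r,b)\pmod p.$$

Take a pair $(G,\mathcal E)$ on $V(r,b)$ fixed by all translations. No edge of $G$ joins two cells. Neither does a member of $\mathcal E$, since $pb<p^2$. Each cell is joined to at most one vertex of $[r]$ by $G$, but to at least two by $G\cup\mathcal E$. So each cell uses at least $p$ members of $\mathcal E$, and hence exactly $p$. It has one $\mathcal E$-neighbour $u$ and one $G$-neighbour $v\ne u$. It contains no edge of $G$, which would give a $C_4$.

Once its bundles are added, this cell becomes a graph attached at $u$ and $v$. All its $u$–$v$ paths have length $\ell+1$, and its cycles have the permitted lengths $2\ell$ and $2\ell+2$. It affects freeness and 2-connectivity just as a bundle of length $\ell+1$ does. This proves the claim.

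*The last length.* Since $M-1\ge h+1$, we reach $\ell=M-1$, and Remark 3 removes the requirement of 2-connectivity. A cycle through two paths of such bundles is longer than $M$. A cycle through exactly one has length at most $M$ only if the ends of the path are adjacent, and then its length is $M$. The number of free diagrams with $b$ such bundles, none closed, is therefore
$$\sum_{G\text{ free on }[r]}\big(r(r-1)-2e(G)\big)^b .$$
Apply Lemma 5. ∎

### 4.2 Even cycles of length not divisible by four

**Proposition 10.** *Suppose that $\Theta$ has even members, none divisible by $4$, and let $2q$ be the largest. Then the number of connected $\{C_3,C_5,\dots,C_q\}$-free graphs with $r$ vertices and $m$ edges is computable.*

**Proof.** Let $G$ be a graph and $\mathcal E$ a family of nonempty sets of its vertices. For each $S\in\mathcal E$, add $M$ new vertices with neighbourhood $S$. Call $(G,\mathcal E)$ *good* if the result is connected and free. Adding more than $M$ such vertices makes no difference.

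Consider a connected free graph on $V(r,b)$, $r\ge1$, fixed by all translations. Its cells are non-adjacent, and each has a hub. No cell contains an edge, since a wheel on $p+1$ vertices contains $C_M$. Thus $c(r+pb)$ counts, modulo $p$, the good pairs on $[r]$ in which $\mathcal E$ is a list of length $b$. Inverting the surjection numbers as before, we can compute the number $\gamma(r,b)$ of good pairs in which $\mathcal E$ is a set of size $b$.

Now consider $\gamma(pr,p^2m)$ modulo a large $p$, with $r\ge2$. Let $(G,\mathcal E)$ be a fixed good pair on $V(0,r)$. No edge of $G$ joins two cells. A member of $\mathcal E$ has fewer than $q$ elements, since $K_{q,q}\supseteq C_{2q}$. If it meets $i$ cells, its orbit has size $p^i$, so $i\le2$.

By connectedness and invariance, for every cell there is a vertex $w$ of another cell that shares a member of $\mathcal E$ with each of its vertices. Suppose the cell contained an edge of $G$, or two elements of one member of $\mathcal E$. Translates would then give a path of length $2q-4$ with both ends in the cell, using only this cell and added vertices. Through $w$ it would close to a $C_{2q}$, which is impossible.

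So $G$ has no edges, and $\mathcal E$ consists of singletons and of pairs meeting two cells. There are at most $r<p$ orbits of singletons, and $p^2$ divides $|\mathcal E|$. Hence there are none. Thus $\mathcal E$ is the complete blow-up of a connected graph $F$ on $[r]$ with $m$ edges.

For any such $F$, the graph with the added vertices is bipartite. For $3\le\ell\le q$, it contains $C_{2\ell}$ exactly when $F$ has a closed walk of length $\ell$. The relevant values of $\ell$ are odd and include $q$. So the pair is good exactly when $F$ has no odd cycle of length at most $q$. The required number is therefore congruent to $\gamma(pr,p^2m)$ modulo $p$. ∎

## 5 From the number of edges to coloured components

From now on $\Theta$ is arbitrary, and the oracle gives $a(n,m)$. A fixed tuple of graph statistics is *accessible* if the number of free graphs on $[n]$ with prescribed values of the tuple is computable. Our statistics are additive over components, so it is equivalent to count connected graphs.

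Put $D(v)=\sum_{u\sim v}d(u)$ and
$$S_i=\sum_vd(v)^i,\qquad W_3=\sum_vd(v)D(v),\qquad W_4=\sum_vD(v)^2 .$$
Let $\nu$ be the number of vertices whose degree is not $2$. Write $\mathbf S=(S_1,\dots,S_K)$, where $K\ge3$ is fixed but arbitrary. Initially only $S_1=2e$ is known to be accessible.

### 5.1 Leaves and bundles

Given a graph $G$ on $[r]$ and a list $v_1,\dots,v_b$ of its vertices, let $t(v)$ be the multiplicity of $v$ in the list. Form $G^t$ by attaching $p\,t(v)$ leaves to each $v$.

**Lemma 11.** *Let $\sigma$ be an accessible additive tuple that includes $S_1$. Suppose that each coordinate of $\sigma(G^t)$ is a polynomial in $p$ of bounded degree, with integer coefficients polynomially bounded in $r+b$. Then the connected free graphs on $[r]$ with a list of $b$ vertices can be counted by all these coefficients.*

**Proof.** For large $p$, prescribing the coefficients is the same as prescribing the value $\sigma(G^t)$. Count the connected free graphs on $V(r,b)$ with this value. They have $m+pb<p^2$ edges, where $m<p$ is the prescribed value of $e(G)$. In a fixed point, the cells are non-adjacent and each has a hub. The number of edges leaves room for only one orbit per cell. So the fixed points are exactly the required graphs $G^t$. ∎

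We often combine this lemma with Lemma 5. If the coefficients determine $\sum_i\varphi(v_i)$ for a vertex statistic $\varphi$, we obtain the power sums of $P_G(y)=\sum_vy^{\varphi(v)}$ for each value of $\sigma(G)$. Expanding at $1$ makes any fixed set of the sums $\sum_v\varphi(v)^i$ accessible together with $\sigma$. Expanding at $0$ does the same for the number of vertices with a fixed value of $\varphi$.

For a diagram, let $t(v)$ be the number of bundle ends at $v$, and let $d(v)$ be the degree in $G$.

**Lemma 12.** *(a) Free diagrams without closed bundles can be counted by $r$, $\mathbf b$ and $e(G)$.*

*(b) If $(\mathbf S,\nu)$ is accessible, free diagrams can be counted by $r$, $\mathbf b$ and the sums $\sum_vd(v)^it(v)^j$ for $1\le i+j\le K$.*

**Proof.** In (a), let $\mathcal K$ be the class of 2-connected free graphs, let $\sigma=e$, and call $e(G)$ the *data* of the diagram $X$. Here we may assume $r\ge2$.

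In (b), let $\mathcal K$ be the class of free graphs in which no component is a cycle, and let $\sigma=(\mathbf S,\nu)$. The data are the stated sums together with $\nu(X^p)$, which is at most $r$ and is independent of $p$. Note that
$$S_i(X^p)=\sum_v\big(d(v)+pt(v)\big)^i+2^ipJ .$$

In both cases, given $\mathbf b$ and $p$, the data determine $\sigma(X^p)$. The converse holds when $p$ is large in terms of $r$ and $\mathbf b$. By Remark 3 it suffices to count the diagrams with $X^p\in\mathcal K$.

We use induction on the largest length $L$ allowed for bundles. With no bundles, the claim follows from the hypotheses and Remark 3. For the inductive step, fix $r$, $\mathbf b$ and the data. Take $p$ large and $B=J$. Let $\mathcal F$ consist of the graphs of $\mathcal K$ on $V(r,B)$ that have the corresponding value of $\sigma$ and have *exactly* $b_\ell$ bundle rotors of length $\ell$ for each $\ell<L$.

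Among the graphs of $\mathcal K$ with this value of $\sigma$, formula (2) and the induction hypothesis give all joint binomial moments of the numbers of bundle rotors of lengths less than $L$. This step uses only that the data determine $\sigma$, so it does not matter that the diagrams involved may have more than $p$ vertices. Binomial inversion then gives $|\mathcal F|$.

The graphs in $\mathcal F$ have fewer than $p^2$ edges, so their rotors are non-adjacent. We claim that each has at most $|\mathbf b|$ rotors, and that in case of equality all its rotors are bundles.

In (a), a rotor of type $(j,l)$ has $w\ge2$ hub orbits. Its quotient is connected, so $x=l-j\ge w-1\ge1$. Deleting it lowers the number of edges minus vertices by $px$, and creates at most $w-1\le x$ new components. The cyclomatic number therefore drops by at least $(p-1)x$. Initially the cyclomatic number is
$$e(G)-r+1+p|\mathbf b|<(p-1)(|\mathbf b|+1).$$
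Deleting the rotors one at a time shows that $\sum x\le|\mathbf b|$. If there are $|\mathbf b|$ rotors, each has $x=1$, so it has two hub orbits and a tree as its quotient. As there is no vertex of degree $1$, it is a bundle.

In (b), we have $\nu<p$, so all vertices of rotors have degree $2$. A rotor without hubs would consist of cycle components. Hence every rotor is a bundle. Those of length at least $L$ share at most $(L-1)b_L$ cells, so there are at most $b_L$ of them. This proves the claim.

In the case of equality, counting cells shows that the $b_L$ remaining bundles have length exactly $L$. Thus the members of $\mathcal F$ with $|\mathbf b|$ rotors are counted by (2) with $J=B$. Now (1) gives the required number of diagrams modulo $p$. The induction has depth at most $M$. ∎

### 5.2 Degrees and short walks

**Lemma 13.** *The pair $(S_1,S_2)$ is accessible.*

**Proof.** *Suppose first that $M\ge5$.* Put $\delta=1$ if $M-1\in\Theta$, and $\delta=0$ otherwise. Let $s(G)$ count the ordered pairs of distinct vertices that are joined by a path of length $2$ or, when $\delta=1$, by an edge.

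Since $2(M-2)>M$, a forbidden cycle uses at most one path from bundles of length $M-2$. So $b$ such bundles, none closed, can be added to a free graph $G$ in $(r(r-1)-s(G))^b$ ways. By Lemmas 12(a) and 5, the pair $(S_1,s)$ is accessible. Moreover,
$$s(G^t)=s(G)+p\sum_vt(v)\big(2d(v)+2\delta-1\big)+p^2\sum_vt(v)^2 .$$
The coefficient of $p$ determines $\sum_id(v_i)$. Lemmas 11 and 5 finish this case.

*Suppose now that $M\le4$.* Put $(j_0,l_0)=(1,3)$ if $\Theta=\{3\}$, and $(j_0,l_0)=(3,5)$ otherwise. A *shape* is a free graph formed by a rotor, its hubs and the edges meeting the rotor. We attach it to a graph by identifying its hubs with distinct vertices. Two hubs form a *critical pair* if adding an edge between them creates a forbidden cycle in the shape.

Attaching several shapes to a free graph gives a free graph exactly when no critical pair lands on an edge. Indeed, a triangle through a rotor lies in that rotor and its hubs, and uses at most one edge outside the shape. If $4\in\Theta$, each cell has at most one hub. A quadrilateral through a rotor then contains an edge inside the rotor, and the same conclusion follows.

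If $\Theta=\{3\}$, a critical pair consists of two hubs of one cell. Otherwise it consists of the hubs of two adjacent cells. Consequently, the only shapes with at most $l_0$ orbits and at least two critical pairs are the following *special* shapes, of type $(j_0,l_0)$:

- for $\Theta=\{3\}$, one cell with three hubs;
- for $4\in\Theta$, three cells joined in a path by two matchings, each cell having its own hub.

Call the other shapes with at most $l_0$ orbits *ordinary*. They have boundedly many cells and can be listed in time polynomial in $p$. Each has at most one critical pair. Let $A_{j,l}$ be the number of ways to extend a free graph by an ordinary rotor of type $(j,l)$ on $j$ given cells. It follows that $A_{j,l}$ is a computable function of the numbers of vertices and edges of that graph.

Take $B=j_0b$, $n'=r+pB$ and $m'=m+pl_0b$, with $p$ large. By inclusion–exclusion, the number of free graphs on $V(r,B)$ with $m'$ edges and no ordinary rotor is
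$$\sum_{I,E}a(n'-pI,\,m'-pE)\,\frac{B!}{(B-I)!}\,[x^Iy^E]\exp\Big(-\sum_{j,l}A_{j,l}\frac{x^jy^l}{j!}\Big).$$
Here $A_{j,l}$ is evaluated at $(n'-pI,\,m'-pE)$. This number is computable.

In these graphs every rotor has at least $l_0$ orbits, with equality only for special shapes. So there are at most $b$ rotors. If there are $b$, they are all special and fill all the cells. The number of such graphs is
$$\sum_GA(G)^b\quad\text{if }\Theta=\{3\},\qquad\frac{(3b)!}{2^b\,b!}\big(p(p-1)\big)^{2b}\sum_GA(G)^b\quad\text{otherwise}.$$
The sums run over the free graphs on $[r]$ with $m$ edges, and respectively
$$A(G)=\binom r3-(r-2)m+\sum_v\binom{d(v)}2,\qquad A(G)=\sum_v\big(r-1-d(v)\big)\big(r-2-d(v)\big).$$
The first expression counts independent triples. The second counts a vertex together with an ordered pair of its non-neighbours.

By (1), we can compute $\sum_GA(G)^b$. In each case $r$, $m$ and $A(G)$ determine $S_2$, so Lemma 5 applies. ∎

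**Lemma 14.** *For every fixed $K\ge3$, the tuple $(\mathbf S,W_3,W_4)$ is accessible.*

**Proof.** Put $D_t(v)=\sum_{u\sim v}t(u)$. With all sums over the vertices of $G$,
$$\begin{aligned}
S_i(G^t)&=\sum(d+pt)^i+pb,\\
W_3(G^t)&=\sum(d+pt)(D+pD_t+2pt),\\
W_4(G^t)&=\sum(D+pD_t+pt)^2+\sum pt\,(d+pt)^2 .
\end{aligned}\tag{3}$$

The coefficient of $p$ in $S_2(G^t)$ determines $\sum_id(v_i)$. Lemma 11 for $(S_1,S_2)$, with Lemma 5 at $y_0=1$, shows that $\mathbf S$ is accessible. Lemma 11 for $\mathbf S$, with Lemma 5 at $y_0=0$, then shows that $(\mathbf S,\nu)$ is accessible.

Next apply Lemma 12(b) to diagrams whose bundles all have length $M-1$. The pairs that may carry a bundle are the distinct non-adjacent pairs, together with the pairs $(v,v)$ if $M-1\ge3$ and $M-1\notin\Theta$. Put $\eta=0$ if the latter pairs are allowed, and $\eta=1$ otherwise. Different bundles impose no constraints on each other. Since $\sum_v d(v)t(v)$ is recorded, we obtain for each value of $\mathbf S$ the power sums of
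$$P_G(y)=\sum_{(u,v)\text{ allowed}}y^{d(u)+d(v)} .$$
Its Taylor coefficients of orders at most $2$ at $1$ determine
$$\sum_{(u,v)\text{ allowed}}\big(d(u)+d(v)\big)^2=2rS_2+2S_1^2-2S_3-2W_3-4\eta S_2 .$$
Hence $(\mathbf S,W_3)$ is accessible.

Finally, the coefficient of $p$ in $W_3(G^t)$ is $2\sum t\,(D+d)$. Together with $S_2(G^t)$, it determines $\sum_iD(v_i)$. One more application of Lemmas 11 and 5 adds $W_4=\sum D^2$ to the tuple. ∎

### 5.3 Coloured components

**Proposition 15.** *Fix a finite set of colours. The connected free vertex-coloured graphs on $[r]$ can be counted jointly by*

- *the number of vertices of each colour;*
- *the number of edges with each pair of end colours;*
- *the number of two-edge paths with each pair of end colours.*

**Proof.** Let the colours be $1,\dots,\kappa$, with prescribed multiplicities $n_i$ summing to $r$. Put $Z=r^3+1$ and $\tau_i=Z^{2^i}$, and represent colour $i$ by $t(v)=\tau_i$. Then $b=\sum n_i\tau_i$ is polynomial in $r$.

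Apply Lemma 11 to $(\mathbf S,W_3,W_4)$ with $K\ge2\kappa$. By (3), the coefficients of $\mathbf S(G^t)$ give all the sums $\sum d^it^j$ with $i+j\le K$. The coefficients of $p^2$ in $W_3(G^t)$ and $W_4(G^t)$ then give $\sum tD_t$ and $\sum D_t^2$.

Require $\sum_vt(v)^j=\sum_in_i\tau_i^j$ for all $j\le2\kappa$. Then $\sum_v\prod_i(t(v)-\tau_i)^2=0$, so $t$ takes only the values $\tau_i$. By Vandermonde inversion, it takes them with multiplicities $n_i$. Each such $t$ comes from the same number of lists, namely $b!/\prod_i(\tau_i!)^{n_i}$.

Now $\sum tD_t$ and $\sum D_t^2$ are the sums of $t(u)t(v)$ over all walks of length $1$ and $2$ respectively, where $u$ and $v$ are the ends. The exponents $2^i+2^j$ with $i\le j$ are distinct. So the digits of these two sums in base $Z$ count the walks with each pair of end colours. The numbers of walks that traverse one edge twice are determined by the edge counts, and can be subtracted. ∎

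## 6 Computations and forbidden cycles

It remains to force a grid. The difficulty is that a grid is held together by short cycles, which our graphs must avoid. One more congruence turns the absence of these cycles into their presence.

### 6.1 Frames

Fix $f\in\#\mathrm P_1$, given by a one-tape machine that never moves left of its first square. Choose a polynomially bounded $N=N(n)$ that exceeds both $n$ and the running time by at least $2$.

We use the usual encoding of runs by $N\times N$ arrays of tiles, one row per configuration (compare [9]). A tile records a tape symbol, the state and chosen transition if the head is present, and the state, if any, passed across each of its vertical sides. A halted machine stays unchanged.

Tiles also carry the marks *left*, *right*, *bottom* and *top* when they lie on those sides. The bottom row is an initial configuration whose symbols $1$ precede the blanks and carry the mark *input*. The top row may contain only an accepting state. Finally, each tile records its *position* in $\mathbb Z_{2M}^2$, with the bottom-left tile at $(0,0)$.

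All these conditions are expressed by a fixed finite tile set with horizontal and vertical compatibility relations. Horizontal compatibility adds $(1,0)$ to the position and preserves the marks top and bottom. Vertical compatibility adds $(0,1)$ and preserves left and right. There are exactly $f(n)$ valid arrays with $n$ input marks.

Define a plane lattice $\Lambda$ from the square grid on $\mathbb Z^2$ as follows.

- If $M=3$, add the diagonals from $(x,y)$ to $(x+1,y+1)$.
- If $M\ge4$, replace each vertical edge in column $x$ by a path. Its length is $\lceil M/2\rceil-1$ for even $x$ and $\lfloor M/2\rfloor-1$ for odd $x$.

Every face of $\Lambda$ has length $M$, and every other cycle is longer. This is clear for $M=3$. For $M\ge4$, a cycle meeting three columns has length at least $4+2(\lfloor M/2\rfloor-1)>M$. A non-facial cycle within two columns has length at least $2M-2$.

**Definition 16.** Take a finite set of *nodes*, each coloured by a tile, with the following maps:

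- a bijection $R$ from the non-right nodes to the non-left nodes, respecting horizontal compatibility;
- a bijection $U$ from the non-top nodes to the non-bottom nodes, respecting vertical compatibility;
- if $M=3$, a bijection $\Delta$ from the nodes that are neither right nor top to those that are neither left nor bottom, adding $(1,1)$ to the position.

Join $v$ to $Rv$ and to $\Delta v$ by edges. Join $v$ to $Uv$ by a path of the length used in $\Lambda$ at that position. Colour each inner vertex of this path by the two end tiles and its rank along the path. If the resulting coloured graph is connected, we call it a *frame*. Its *census* gives the number of nodes with each position and each set of marks.

Each colour determines a position in the torus $\Lambda/(2M\mathbb Z)^2$. This maps a frame homomorphically to the torus, injectively on every neighbourhood. The census $\chi$ determines the numbers of vertices and edges. Let $F(\chi)$ be the number of labelled free frames with census $\chi$.

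**Lemma 17.** *The number $F(\chi)$ is computable.*

**Proof.** A connected coloured graph is a frame exactly when the following hold:

1. each edge joins two colours that are allowed to be adjacent by Definition 16;
2. no two-edge path has ends of the same position;
3. twice the number of edges equals the sum of the degrees prescribed by the colours.

Indeed, the first two conditions give each vertex at most one neighbour in each prescribed direction, and no other neighbours. The third forces all these neighbours to exist. Now sum the counts of Proposition 15 over the polynomially many admissible values. ∎

From now on, $\chi$ is the census of the $N\times N$ array with $n$ input marks. Let $r$ and $\mu$ be the number of vertices and the cyclomatic number of a frame with this census. Thus $\mu=(N-1)^2$ if $M\ge4$, and $\mu=2(N-1)^2$ if $M=3$.

A cycle of length at most $M$ in any frame maps to a non-backtracking closed walk in the torus. This walk is too short to wind around the torus, so it lifts to a face of $\Lambda$. We call these cycles the *faces* of the frame. A frame is free exactly when it has no faces.

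**Lemma 18.** *A frame with census $\chi$ has at most $\mu$ faces. Exactly $r!\,f(n)$ labelled frames attain this bound, and in each of them the faces form a basis of the cycle space over any field.*

**Proof.** The lower-left node of a face is neither right nor top. There are $(N-1)^2$ such nodes. Each is the lower-left node of at most one face, or at most two if $M=3$. This gives the bound. In case of equality, $RU=UR$ at all these nodes, and both equal $\Delta$ when $M=3$.

Assume equality, and let $o$ be the unique bottom-left node. Since $R$ is injective and $o$ is not in its image, iterating $R$ from $o$ gives a row of $\alpha$ nodes ending at a right node. Likewise, $U$ gives a column of $\alpha'$ nodes ending at a top node.

By commutation and preservation of marks, $R^xU^yo$ is defined for $0\le x<\alpha$ and $0\le y<\alpha'$. It has the side marks of $(x,y)$ in that rectangle. These nodes are distinct, because $x$ and $y$ are the numbers of times $R^{-1}$ and $U^{-1}$ can be applied. They are closed under all the maps and their inverses, so by connectedness they are all the nodes. The census forces $\alpha=\alpha'=N$.

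The frame is therefore a valid array with $n$ input marks, drawn as a plane piece of $\Lambda$. Its faces form a basis of its cycle space. It has no nontrivial colour-preserving automorphism, so it has $r!$ labellings. Conversely, every valid array with $n$ input marks gives such a frame. ∎

### 6.2 Cyclic covers

**Proposition 19.** *For every large prime $p$,*
$$F(p\chi)\equiv(-p)^{r-1}\big((-1)^\mu\,r!\,f(n)-F(\chi)\big)\pmod{p^r}.\tag{4}$$

**Proof.** Place the free frames with census $p\chi$ on $V(0,r)$. Their degrees are at most $6<p$, so rotors have no hubs. By connectedness, a rotor must be the whole frame. By (1), modulo $p^r$ we need only count the frames whose stabilizer is a line with full support. There are $(p-1)^{r-1}$ such lines. Rescaling the cells shows that they all give the same count, so take the diagonal line.

A frame invariant under this line has as its quotient a frame $\Gamma$ on $[r]$ with census $\chi$. The quotient is simple, since a vertex and its neighbours have pairwise distinct positions. The frame is recovered from $\Gamma$ and an antisymmetric function $\omega$ from the oriented edges of $\Gamma$ to $\mathbb Z_p$, by joining $(u,x)$ to $(v,x+\omega(u,v))$. Every such lift of a frame is again a frame, provided it is connected.

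Summing $\omega$ along cycles gives a linear form $\lambda$ on the $\mu$-dimensional cycle space of $\Gamma$ over $\mathbb Z_p$. Each form arises from $p^{r-1}$ functions $\omega$. The lift is connected exactly when $\lambda\ne0$. It is free exactly when $\lambda$ is nonzero on every face of $\Gamma$. We count the forms satisfying both conditions.

- If $\Gamma$ has no faces, there are $p^\mu-1\equiv-1$ forms modulo $p$. There are $F(\chi)$ such frames $\Gamma$.
- If $\Gamma$ has faces that do not span the cycle space, the admissible forms are closed under adding the annihilator of their span. This annihilator is nonzero, so their number is divisible by $p$.
- If the faces span, there are $\mu$ of them and they form a basis. There are then $(p-1)^\mu\equiv(-1)^\mu$ forms. By Lemma 18, there are $r!\,f(n)$ such frames $\Gamma$.

Adding these contributions and multiplying by $(p(p-1))^{r-1}$ gives (4). ∎

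### 6.3 Completeness results

**Proof of Theorem 2.** Encode the pair $(n,k)$ as one unary integer. The problem lies in $\#\mathrm P_1$, since a machine can guess a graph and test it.

Conversely, let $f\in\#\mathrm P_1$. With an oracle for $c(n,m)$, Lemma 17 gives $F(\chi)$ and $F(p\chi)$. For large $p>r$, congruence (4) determines $f(n)$ modulo $p$. By Remark 4, $f(n)$ is computable.

Finally, the fixed-point count in Lemma 11 with $b=1$ gives, for large $p$,
$$c(n+p,\,n+p+k)\equiv n\,c(n,n+k)\pmod p .$$
Choose the primes so that also $(n+p)^\varepsilon\ge k$. Every value of $c$ is then computable from values in the restricted range. ∎

**Proof of Theorem 1.** Both sequences lie in $\#\mathrm P_1$, and each is computable from the other by Remark 3. In case (i), Proposition 9 computes from them the two-parameter counts for $\Theta$. In case (ii), Proposition 10 computes the two-parameter counts for the nonempty set $\{3,5,\dots,q\}$. In either case, Theorem 2 completes the proof. ∎
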